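# Non-Einstein Ricci shrinkers on spheres and projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large $N$ we construct non-Einstein gradient shrinking Ricci solitons on $\mathbb{CP}^N$, on $\mathbb{HP}^N$ and on the standard sphere $S^{4N+3}$. They have generic holonomy, and their number grows at least linearly in $N$. Those on the projective spaces have positive sectional curvature, which answers a question of Eminenti, La Nave and Mantegazza. On $\mathbb{CP}^N$ they can be chosen with pinching tending to $1/4$ and with bi-Lipschitz distance to the Fubini–Study metric tending to zero. The proof is a singular perturbation argument in the reciprocal of the dimension and uses no computer assistance.

## 1. Introduction

A compact *Ricci shrinker* is a closed Riemannian manifold $(M,g)$ with a function $f$ such that
$$\operatorname{Ric}+\nabla^2f=\Lambda g,\qquad \Lambda>0 .$$
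It is Einstein exactly when $f$ is constant.

Many results say that shrinkers on the rank one symmetric spaces, or shrinkers of positive curvature, must be standard.

- The Fubini–Study metric on $\mathbb{CP}^N$ is isolated among shrinkers. This is due to Kröncke [Kr] for even $N$ and to Li and Zhang [LZ] for all $N$. Fang and Li [FL] extended such rigidity to generalized cylinders.
- A shrinker with positive curvature operator, or with strictly $1/4$-pinched curvature, is a space form [BWi, BS].
- A cohomogeneity one shrinker on $S^4$ is round [DeW].

Eminenti, La Nave and Mantegazza asked whether a compact non-Einstein shrinker can have positive sectional curvature [ELM, Problem C.4].

Examples have been scarce. Until recently all known compact non-Einstein shrinkers came from Kähler ones [Ko, Ca1, WZ, DW] by taking products and quotients, and finding others was a well-known problem [Ca2, §9]. Buttsworth and Wood [BWo] have just given a computer-assisted construction of one further example, on the eight-manifold $SU(3)\times_{T^2}\mathbb{CP}^1$. To our knowledge, no non-Einstein shrinker was known on any sphere or projective space, and none was known with positive sectional curvature.

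**Theorem A.** *There are $c>0$ and $N_0$ such that, for every $N\ge N_0$, each of the manifolds*
$$\mathbb{CP}^N,\qquad \mathbb{HP}^N,\qquad S^{4N+3}$$
*carries at least $cN$ pairwise non-homothetic non-Einstein Ricci shrinkers. Their holonomy is the full special orthogonal group, and they are nowhere locally Kähler or locally reducible. Those on $\mathbb{CP}^N$ and $\mathbb{HP}^N$ have positive sectional curvature.*

The shrinkers on $S^{4N+3}$ are invariant under the Hopf action of $Sp(1)$. They therefore descend to the quotient by any finite subgroup of $Sp(1)$, for example to $\mathbb{RP}^{4N+3}$.

Normalize $g_{FS}$ by $1\le\sec\le4$.

**Theorem B.** *For every $\delta>0$ and all sufficiently large $N$, there is a non-Einstein shrinker $g$ on $\mathbb{CP}^N$, with the same constant $\Lambda=2(N+1)$ as $g_{FS}$, such that*
$$(1-\delta)g_{FS}\le g\le(1+\delta)g_{FS},\qquad 1-\delta\le\sec_g\le4+\delta .$$

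So the local uniqueness theorem of [LZ] has no global version, and its radius of validity, relative to the diameter, must tend to zero as $N\to\infty$. Also, no pinching constant below $1/4$ forces shrinkers to be Einstein in all dimensions.

We do not estimate $N_0$, and we do not claim positive curvature for the examples on spheres.

**Method.** We use cohomogeneity one metrics and let $\varepsilon$ be roughly the reciprocal of the dimension. As the radial coordinate we take an eigenfunction of the drift Laplacian. At $\varepsilon=0$ the equations become first order, and on the projective spaces they are solved by Hopf quotients of ellipsoids. An algebraic condition at the next order selects the ellipsoid. On the sphere we add a small Hopf fibre of variable size, in the spirit of Jensen's Einstein metric [Je].

The perturbation is singular, because $\varepsilon$ multiplies the second derivatives. We get uniform estimates by working with functions holomorphic on a disc containing the orbit interval. The simplification of Einstein's equations in large dimension is familiar in general relativity; see [ES].

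## 2. The equations

Let $\mathbb K=\mathbb C$ or $\mathbb H$, and let $k=\dim\operatorname{Im}\mathbb K\in\{1,3\}$. Let $p,q\ge2$ and $N=p+q+1$. Put
$$d_1=(k+1)p,\quad d_2=(k+1)q,\quad n_i=d_i+k+1,\quad \varepsilon=\frac1{n_1+n_2},\quad \nu_i=\varepsilon n_i .$$
Thus $\nu:=\nu_1=(p+1)/(N+1)$ and $\nu_2=1-\nu$.

On the unit sphere of $\mathbb K^{p+1}\oplus\mathbb K^{q+1}$, with points $(z_1,z_2)$, set
$$x=|z_1|^2,\qquad \theta_i=\frac{\operatorname{Im}(z_i^*dz_i)}{|z_i|^2},\qquad \sigma=\theta_1-\theta_2 .$$
Let $g_1,g_2$ be the pullbacks of the Fubini–Study metrics of $\mathbb{KP}^p$ and $\mathbb{KP}^q$, so that
$$|dz_i|^2=(d|z_i|)^2+|z_i|^2(g_i+|\theta_i|^2).$$

In the *projective case* we consider the metrics
$$g=\frac{dx^2}{\varphi}+A\,g_1+B\,g_2+C\,|\sigma|^2\qquad\text{on }\mathbb{KP}^N. \tag{2.1}$$
In the *sphere case* we take $\mathbb K=\mathbb H$ and consider
$$\hat g=g+D\,|\omega|^2,\qquad \omega=\lambda\theta_1+(1-\lambda)\theta_2\qquad\text{on }S^{4N+3}. \tag{2.2}$$
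All coefficients are functions of $x\in[0,1]$, and a prime denotes $d/dx$. The metric $g_{FS}$ has $A=x$, $B=1-x$ and $C=\varphi/4=x(1-x)$.

**Convention.** Anything in brackets $[\![\ ]\!]$ is present only in the sphere case.

**Lemma 2.1.** *Suppose that*
$$\frac Ax,\quad \frac B{1-x},\quad \frac C{x(1-x)},\quad \frac\varphi{x(1-x)} \tag{2.3}$$
*are smooth and positive on $[0,1]$, and that*
$$A'(0)=C'(0)=4/\varphi'(0),\qquad B'(1)=C'(1)=4/\varphi'(1).$$
*Then $g$ is a smooth metric, and it depends continuously on the functions (2.3) in the $C^\infty$ topology. If also $D>0$ and $\lambda$ are smooth, with $\lambda(0)=0$ and $\lambda(1)=1$, then $\hat g$ is a smooth metric.*

*Proof.* Near $x=0$, the tensor $g-A'(0)g_{FS}$ is a combination, with coefficients smooth in $x$, of the smooth tensors
$$g_2,\qquad dx^2,\qquad |x\sigma|^2,\qquad x^2g_1=x|dz_1|^2-\tfrac14dx^2-|x\theta_1|^2 .$$
The last three vanish at $x=0$. There $g=A'(0)|dz_1|^2+B(0)g_2$ is positive definite. Also $\omega=\theta_2+(\lambda/x)\,x\sigma$ is a smooth principal connection near $x=0$. The end $x=1$ is symmetric. ∎

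Introduce constants $x_0\in(0,1)$ and $\eta\in\mathbb R$, and put
$$y=x-x_0,\qquad \ell=1+\varepsilon\eta,\qquad \Lambda=\ell/\varepsilon .$$
We shall always have
$$A'(0)=C'(0)=\frac4{\varphi'(0)}=\frac{\nu_1}{x_0},\qquad B'(1)=C'(1)=\frac4{\varphi'(1)}=-\frac{\nu_2}{1-x_0}. \tag{2.4}$$
Define the potential by
$$f'=\frac{\varphi'}{2\varphi}+\frac{d_1A'}{2A}+\frac{d_2B'}{2B}+\frac{kC'}{2C}+\Big[\!\!\Big[\frac{3D'}{2D}\Big]\!\!\Big]+\frac{2y}{\varepsilon\varphi}. \tag{2.5}$$
By (2.4) the residues at the two endpoints are $n_i/2-n_i/2=0$, so $f$ is smooth. Equation (2.5) says that $\Delta_fx=-2y/\varepsilon$, where $\Delta_f=\Delta-\nabla_{\nabla f}$. Hence, on functions of $x$,
$$Tu:=\tfrac\varepsilon2\Delta_fu=\tfrac\varepsilon2\varphi u''-yu' .$$

Define
$$\begin{aligned}
r_A&=\frac{d_1+3k-1}{A}-\frac{2kC}{A^2}-\Big[\!\!\Big[\frac{6D\lambda^2}{A^2}\Big]\!\!\Big],\\
r_B&=\frac{d_2+3k-1}{B}-\frac{2kC}{B^2}-\Big[\!\!\Big[\frac{6D(1-\lambda)^2}{B^2}\Big]\!\!\Big],\\
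r_C&=\frac{k-1}C+\frac{d_1C}{A^2}+\frac{d_2C}{B^2}-\Big[\!\!\Big[\frac{4D\lambda^2(1-\lambda)^2}{C^2}+\frac{D\varphi\lambda'^2}{2C}\Big]\!\!\Big],\\
\Sigma&=\frac\varphi4\Big(d_1\frac{A'^2}{A^2}+d_2\frac{B'^2}{B^2}+k\frac{C'^2}{C^2}\Big)+\Big[\!\!\Big[\frac{3\varphi D'^2}{4D^2}+\frac{3D\varphi\lambda'^2}{2C}\Big]\!\!\Big].
\end{aligned}$$
In the sphere case define also
$$r_D=\frac2D+DY,\qquad Y=\frac{d_1\lambda^2}{A^2}+\frac{d_2(1-\lambda)^2}{B^2}+\frac{2\lambda^2(1-\lambda)^2}{C^2}+\frac{\varphi\lambda'^2}{2C}.$$

**Lemma 2.2.** *The metric (2.1), respectively (2.2), is a shrinker with potential $f$ and constant $\Lambda$ if the following expressions vanish on $(0,1)$:*
$$\begin{aligned}
E_h&=T\log h+\ell-\varepsilon r_h\qquad(h=A,B,C,[\![D]\!]),\\
E_\varphi&=-T\log\varphi+\ell-2+\varepsilon\Big(\Sigma-\frac{\varphi'^2}{4\varphi}\Big),
\end{aligned}$$
*and, in the sphere case,*
$$E_\lambda=T\lambda+\frac\varepsilon2\varphi\Big(\log\frac DC\Big)'\lambda'-\varepsilon C\Big(\frac{d_1\lambda}{A^2}-\frac{d_2(1-\lambda)}{B^2}\Big)-\frac{2\varepsilon\lambda(1-\lambda)(1-2\lambda)}C .$$

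*Proof. Projective case.* The metric is invariant under the unitary groups of the two summands, and under complex conjugation if $\mathbb K=\mathbb C$. The isotropy group acts on the four summands of (2.1) by inequivalent irreducible representations. So $\operatorname{Ric}+\nabla^2f$ is diagonal, and scalar on each summand.

A level set of $x$ fibres over $\mathbb{KP}^p\times\mathbb{KP}^q$ with totally geodesic round fibres $S^k$ of radius $\sqrt C$. Its integrability tensor is that of the Hopf fibration on each factor and vanishes on mixed pairs. Since $\operatorname{Ric}_{g_i}=(d_i+3k-1)g_i$, O'Neill's formulas [Be, 9.36] show that the Ricci eigenvalues of the level set are $r_A,r_B,r_C$.

Let a dot denote the derivative in arclength $t$, let $L$ be the shape operator of the level sets, and let $\xi=\operatorname{tr}L-\dot f$. The tangential part of $\operatorname{Ric}+\nabla^2f$ is the Ricci endomorphism of the level set minus $\dot L+\xi L$. Its normal part is $-\dot\xi-\operatorname{tr}L^2$ (see [DW]). Here $\operatorname{tr}L^2=\Sigma$ and $\Delta_fu=\ddot u+\xi\dot u$. The tangential eigenvalues are thus $r_h-\frac12\Delta_f\log h$, which gives $E_h$.

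Differentiating $\ddot x+\xi\dot x=-2y/\varepsilon$ and using $\dot x=\sqrt\varphi$, we find
$$-\dot\xi=\frac2\varepsilon+\frac{\Delta_f\sqrt\varphi}{\sqrt\varphi}=\frac2\varepsilon+\frac12\Delta_f\log\varphi+\frac{\varphi'^2}{4\varphi}.$$
This gives $E_\varphi$.

*Sphere case.* Put $F=f-\frac32\log D$. On functions of $x$, the drift Laplacians of $(g,F)$ and $(\hat g,f)$ agree. Let $\Omega=d\omega+\omega\wedge\omega$, and write $|\Omega|^2=\sum_{i,j}|\Omega(e_i,e_j)|^2$ for a $g$-orthonormal frame. For horizontal $e$ and unit vertical $V$, the submersion formulas give
$$\begin{aligned}
(\operatorname{Ric}_{\hat g}+\nabla^2f)(e,e)&=(\operatorname{Ric}_g+\nabla^2F)(e,e)-\tfrac34(e\log D)^2-\tfrac D2|\iota_e\Omega|^2,\\
(\operatorname{Ric}_{\hat g}+\nabla^2f)(V,V)&=\tfrac2D+\tfrac D{12}|\Omega|^2-\tfrac12\Delta_f\log D .
\end{aligned}$$
The second line uses that the vertical block is scalar, by symmetry. The mixed block vanishes exactly when the weighted Yang–Mills equation $\operatorname{div}^\omega(e^{-F}D\,\Omega)=0$ holds.

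If $\Omega_i$ is the curvature of $\theta_i$, then
$$\Omega=\lambda\Omega_1+(1-\lambda)\Omega_2-\lambda(1-\lambda)\,\sigma\wedge\sigma+d\lambda\wedge\sigma .$$
The three components of $\Omega_i$ are twice the local Kähler forms of $g_i$. So for unit $e$ in the $A$, $B$, $C$ and radial directions, $|\iota_e\Omega|^2$ equals
$$\frac{12\lambda^2}{A^2},\qquad\frac{12(1-\lambda)^2}{B^2},\qquad\frac{8\lambda^2(1-\lambda)^2}{C^2}+\frac{\varphi\lambda'^2}C,\qquad\frac{3\varphi\lambda'^2}C .$$
Hence $|\Omega|^2=12Y$, and we obtain the bracketed terms and $E_D$.

Finally, $\operatorname{div}^\omega(e^{-F}D\,\Omega)$ is an invariant one-form with values in the adjoint bundle. By Schur's lemma it is a function of $x$ times $\sigma=\partial\omega/\partial\lambda$. It therefore vanishes exactly when $\lambda$ satisfies the Euler–Lagrange equation of $\int DYe^{-F}dV_g$. That equation is $E_\lambda=0$. ∎

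## 3. The ansatz

Put
$$s_1=\frac1{x_0},\qquad s_2=-\frac1{1-x_0},\qquad m_j=\nu_1s_1^j+\nu_2s_2^j .$$
The model coefficients are
$$A_0=\nu_1(1+s_1y)=\frac{\nu_1x}{x_0},\qquad B_0=\nu_2(1+s_2y)=\frac{\nu_2(1-x)}{1-x_0},$$
$$\frac1{C_0}=\frac1{A_0}+\frac1{B_0},\qquad \frac1{\varphi_0}=\frac14\sum_{i=1}^2\frac{\nu_is_i^2}{1+s_iy},\qquad \lambda_0=\frac{C_0}{B_0},\qquad U_0=1+\tau y .$$
Here $\tau$ is one more constant, used in the sphere case. Note that $A_0+B_0=1+m_1y$.

Let $g_0$ be the metric (2.1) with the model coefficients. Completing the square in $\theta_1,\theta_2$ gives
$$\frac{\nu_1}{x_0}|dz_1|^2+\frac{\nu_2}{1-x_0}|dz_2|^2=g_0+(A_0+B_0)\,|\lambda_0\theta_1+(1-\lambda_0)\theta_2|^2 . \tag{3.1}$$
So $g_0$ is the Hopf quotient of an ellipsoid.

We look for solutions of the form
$$\begin{gathered}
A=A_0+\varepsilon x^2\alpha,\qquad B=B_0+\varepsilon(1-x)^2\beta,\qquad \frac1C=\frac1{C_0}+\gamma,\qquad\frac1\varphi=\frac1{\varphi_0}+\psi,\\
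[\![\ \lambda=\lambda_0+C_0\mu,\qquad D=2\varepsilon U,\qquad U=U_0+\varepsilon xv\ ]\!].
\end{gathered}\tag{3.2}$$
The unknown is $X=(u,\zeta)$, where
$$u=(\alpha,\beta,\gamma,\psi,[\![\mu,v]\!]),\qquad \zeta=(x_0,\eta,[\![\tau]\!]).$$
The conditions (2.4), $\lambda(0)=0$ and $\lambda(1)=1$ hold automatically.

Set $\bar E=(1-x)E_A+xE_B$ and
$$\mathcal F(X)=\Big(\frac{E_A}\varepsilon,\ \frac{E_B}\varepsilon,\ \frac{E_C-\bar E}C,\ \frac{E_\varphi-\bar E}\varphi,\ \Big[\!\!\Big[\frac{E_\lambda}C,\ \frac{E_D}\varepsilon\Big]\!\!\Big]\Big).$$
We call the components $\mathcal F_A,\mathcal F_B,\mathcal F_C,\mathcal F_\varphi,\mathcal F_\lambda,\mathcal F_D$. If $\mathcal F(X)=0$, all the expressions in Lemma 2.2 vanish.

Since $(T+1)A_0=\nu_1$ and $(T+1)U_0=1$, the divisions by $\varepsilon$ can be carried out exactly:
$$A\,\mathcal F_A=(T+1)(x^2\alpha)-\frac{\varphi A'^2}{2A}+\eta A-(2k-2)+\frac{2kC}A+\Big[\!\!\Big[\frac{6D\lambda^2}A\Big]\!\!\Big], \tag{3.3}$$
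$$U\,\mathcal F_D=(T+1)(xv)-\frac{\varphi U'^2}{2U}+\eta U-2U^2\,\varepsilon Y . \tag{3.4}$$
The formula for $\mathcal F_B$ follows by the symmetry that swaps the indices $1,2$ and replaces $x,x_0,\lambda$ by $1-x,1-x_0,1-\lambda$.

**Lemma 3.1.** *Suppose that $u$ is holomorphic near $0$ and $1$, and that the functions (2.3) $[\![$and $U]\!]$ do not vanish there. Then $\mathcal F(X)$ is holomorphic near $0$ and $1$.*

*Proof.* By symmetry it suffices to consider $x=0$. The right side of (3.3) is holomorphic, with value $-2-(2k-2)+2k=0$ at $0$. So $\mathcal F_A$ is holomorphic. The components $\mathcal F_B$ and $\mathcal F_D$ are visibly holomorphic. It remains to show that $E_C-E_A$, $E_\varphi-E_A$ and $E_\lambda$ are $O(x)$.

With $A_1=\nu_1/x_0$, write
$$A=A_1x(1+ax+\cdots),\qquad\varphi=\frac{4x}{A_1}(1+bx+\cdots),\qquad C=A_1x(1+cx+\cdots).$$
Put $e=\varepsilon/A_1$, so that $x_0=n_1e$. Put $\Pi=(n_1-2)e/x$. Let $J=6\varepsilon D(0)\lambda'(0)^2/A_1^2$ in the sphere case, and $J=0$ otherwise. Modulo $O(x)$ we have
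$$\begin{aligned}
T\log A&=\Pi-1+e(n_1a-2b),\\
T\log C&=\Pi-1+e(n_1c-2b),\\
T\log\varphi&=\Pi-1+e(n_1-2)b,\\
\varepsilon r_A&=\Pi-e\big((n_1-2-2k)a+2kc\big)-J,\\
\varepsilon r_C&=\Pi+e\big((d_1-k+1)c-2d_1a\big)-J,\\
\varepsilon\Big(\Sigma-\frac{\varphi'^2}{4\varphi}\Big)&=\Pi+e(n_1-2)b+2e(d_1a+kc-b)+J .
\end{aligned}$$
Thus $E_A$, $E_C$ and $E_\varphi$ all equal $\ell-1+2e(d_1a+kc-b)+J+O(x)$. In the sphere case $n_1=d_1+4$, so
$$E_\lambda(0)=e\lambda'(0)(n_1-2-d_1-2)=0.\qquad∎$$

We record the form of $\mathcal F$. The dimensions enter only through $\varepsilon d_i=\nu_i-(k+1)\varepsilon$, and second derivatives enter only through $T$. Using (3.3) and (3.4), we get
$$\mathcal F(X)(x)=\mathcal G\big(x,\varepsilon,\nu,\zeta,u(x),u'(x),\varepsilon u''(x)\big) \tag{3.5}$$
for a fixed rational function $\mathcal G$. Apart from $x$, $1-x$, $x_0$, $1-x_0$ and $\nu_i$, the only factors in its denominators are
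$$\frac Ax,\quad\frac B{1-x},\quad A_0+B_0,\quad\frac{x(1-x)}{\varphi_0},\quad1+\gamma C_0,\quad1+\psi\varphi_0,\quad[\![U]\!]. \tag{3.6}$$
In particular $\mathcal G$ is regular at $\varepsilon=0$.

Call the last argument of $\mathcal G$ by the name $Z$. At $\varepsilon=0$ and $\gamma=\psi=0$,
$$\mathcal G=\Theta\cdot\big(\tfrac12\varphi_0Z-yu'\big)+(\text{terms independent of }u'\text{ and }Z), \tag{3.7}$$
where
$$\Theta=\operatorname{diag}\big(x^2/A_0,\ (1-x)^2/B_0,\ -1,\ 1,\ [\![1,\ x/U_0]\!]\big).$$
The term $\bar E=\varepsilon((1-x)\mathcal F_A+x\mathcal F_B)$ does not contribute to (3.7).

## 4. The limit problem

Let $\mathcal F^0(X)=\mathcal G(x,0,\nu,\zeta,u,u',0)$. The identity $(y/(1+sy))'=(1+sy)^{-2}$ gives
$$\Big(\frac y{A_0}\Big)'=\frac{\nu_1}{A_0^2},\qquad\Big(\frac y{B_0}\Big)'=\frac{\nu_2}{B_0^2},\qquad\Big(\frac y{\varphi_0}\Big)'=\frac{\nu_1A_0'^2}{4A_0^2}+\frac{\nu_2B_0'^2}{4B_0^2}.$$
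Substituting these, we find
$$\mathcal F_C^0=(y\gamma)',\qquad\mathcal F^0_\varphi=-(y\psi)',\qquad[\![\mathcal F^0_\lambda=-(y\mu)'-y\gamma\lambda']\!]. \tag{4.1}$$

Now take $\gamma=\psi=\mu=0$, and write $w_1=x^2\alpha$, $w_2=(1-x)^2\beta$, $w_3=xv$. Then $A_0\mathcal F_A^0$, $B_0\mathcal F_B^0$ and $[\![U_0\mathcal F_D^0]\!]$ equal
$$w_i-yw_i'+H_i\qquad(i=1,2,[\![3]\!]), \tag{4.2}$$
where
$$H_1=\eta A_0-\frac{\varphi_0A_0'^2}{2A_0}-(2k-2)+\frac{2kB_0}{1+m_1y},\qquad H_3=\eta U_0-\frac{\varphi_0\tau^2}{2U_0}-\frac{2U_0^2}{(1+m_1y)^2},$$
and $H_2$ is $H_1$ with $A_0$ and $B_0$ interchanged.

The derivative of $w-yw'$ vanishes at $x_0$. So (4.2) can vanish only if $H_i'(x_0)=0$. At $x_0$ we have $\varphi_0=4/m_2$ and $\varphi_0'/\varphi_0=m_3/m_2$. With
$$P_j(s)=s^2\Big(\frac{m_3}{m_2}-s\Big)+j\,m_2(s-m_1),$$
differentiation gives
$$R_i:=\frac{H_i'(x_0)}{\nu_i}=\eta s_i-\frac{2P_k(s_i)}{m_2}\quad(i=1,2),\qquad R_3:=H_3'(x_0)=\eta\tau-\frac{2P_2(\tau)}{m_2}.$$
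Write $R=(R_1,R_2,[\![R_3]\!])$.

Call $\nu\in(0,1)$ **admissible** if $\nu\ne\frac12$ when $\mathbb K=\mathbb C$, and if $\nu(1-\nu)<\frac1{12}$ when $\mathbb K=\mathbb H$.

**Lemma 4.1.** *For admissible $\nu$, the map $\zeta\mapsto R$ has a zero with invertible Jacobian, at which $\eta=0$, $m_1\neq0$ $[\![$and $U_0>0$ on $[0,1]\,]\!]$. For $\mathbb K=\mathbb C$ this zero has $x_0=\frac12$.*

*Proof.* We have $s_1-m_1=\nu_2(s_1-s_2)$ and $m_3-s_1m_2=-s_2^2(s_1-m_1)$, and symmetrically for $s_2$. Put $\rho=x_0/(1-x_0)$. Then, for $i=1,2$,
$$R_i=\eta s_i-2(s_i-m_1)\kappa,\qquad \kappa=k-\frac{s_1^2s_2^2}{m_2^2}=k-\Big(\frac{\nu_1}\rho+\nu_2\rho\Big)^{-2}.$$
Take $\eta=0$, and let $\rho$ solve
$$\frac{\nu_1}\rho+\nu_2\rho=\frac1{\sqrt k}. \tag{4.3}$$
Then $R_1=R_2=0$, and
$$\det\frac{\partial(R_1,R_2)}{\partial(\eta,x_0)}=2m_1(s_1-s_2)\frac{d\kappa}{dx_0}.$$
So we need a simple root of (4.3) with $m_1\ne0$.

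If $k=1$, take $\rho=1$. This root is simple, and $m_1=2(\nu_1-\nu_2)\ne0$, because $\nu_1\neq\nu_2$.

If $k=3$, admissibility says that (4.3) has two simple positive roots. Take either one. If $m_1=0$, then $\rho=\nu_1/\nu_2$ and the left side of (4.3) equals $1$, which is false. So $m_1\neq0$.

In the sphere case we still have to choose $\tau$. Since $P_3(s_i)=0$, we have $P_2(s_i)=-m_2(s_i-m_1)$. As $s_2<m_1<s_1$, this gives
$$P_2(s_2)>0>P_2(s_1).$$
So $P_2$ has a root $\tau\in(s_2,s_1)$ of odd multiplicity. The derivative $P_2'=-3s^2+2(m_3/m_2)s+2m_2$ has distinct roots, so $\tau$ is simple. Thus $R_3=0$ and $\partial_\tau R_3\neq0$, while $R_1,R_2$ do not involve $\tau$.

Finally, $U_0$ is a strict convex combination of $1+s_1y=x/x_0$ and $1+s_2y=(1-x)/(1-x_0)$. Hence it is positive on $[0,1]$. ∎

Fix an admissible $\nu_*$ and such a zero $\zeta_*$. Write $y_*$ and $\varphi_*$ for the corresponding $y$ and $\varphi_0$.

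**The disc.** Put $z=2x-1$. Then
$$y_*=\frac{z-z_*}2,\qquad\varphi_*=\frac{1-z^2}{a+bz},$$
for real constants with $|z_*|<1$ and $a>|b|$. On $|z|=1$,
$$\operatorname{Re}\big[(1-z_*/z)(a+bz)\big]=a-bz_*+(b-az_*)\operatorname{Re}z .$$
This is affine in $\operatorname{Re}z$ and positive at $z=\pm1$, so it is positive on the whole circle.

Let $\mathbb D=\{x\in\mathbb C:|z|<r\}$ and $\Gamma=\partial\mathbb D$. Choose $r>1$ so close to $1$ that
$$\operatorname{Re}\big[(1-z_*/z)(a+bz)\big]>0\quad\text{on }\Gamma, \tag{4.4}$$
and that, at $(\nu_*,\zeta_*)$, the affine functions $a+bz$, $A_0+B_0$ and $[\![U_0]\!]$ have no zero on $\overline{\mathbb D}$.

**Lemma 4.2.** *For $\nu=\nu_*$ there is a solution $X_*=(u_*,\zeta_*)$ of $\mathcal F^0=0$, with $\gamma=\psi=\mu=0$ and with $u_*$ holomorphic near $\overline{\mathbb D}$ and real on the real axis. The linearization of $\mathcal F^0$ at $X_*$ annihilates no nonzero pair $(\tilde u,\tilde\zeta)$ with $\tilde u$ holomorphic on $\mathbb D$.*

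*Proof.* The $H_i$ are holomorphic near $\overline{\mathbb D}$, and $H_i/y^2$ has zero residue at $x_0$. So $w_i=y\int H_i\,y^{-2}dx$ is holomorphic and makes (4.2) vanish. By adding real multiples of $y$ we arrange $w_1(0)=w_2(1)=w_3(0)=0$. Since $H_1(0)=H_2(1)=0$, the equations then give $w_1'(0)=w_2'(1)=0$. This defines $\alpha$, $\beta$ and $v$.

Let $(\tilde u,\tilde\zeta)$ be in the kernel. A holomorphic function $h$ with $(yh)'=0$ vanishes, so (4.1) gives $\tilde\gamma=\tilde\psi=\tilde\mu=0$. When $\gamma=\psi=\mu=0$, the derivative of (4.2) at $x_0$ is $H_i'(x_0)$, for every $\zeta$ and every $w_i$. Linearizing this identity at $X_*$ gives $dR(\tilde\zeta)=0$. Hence $\tilde\zeta=0$.

Now $\tilde w_i-y\tilde w_i'=0$, so $\tilde w_i$ is a multiple of $y$. It vanishes at an endpoint, so it is zero. ∎

## 5. The perturbation argument

Let $\mathcal A$ be the real Banach algebra of functions that are continuous on $\overline{\mathbb D}$, holomorphic on $\mathbb D$ and real on the real axis. Its norm is $\|h\|=\max_{\overline{\mathbb D}}|h|=\max_\Gamma|h|$.

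Let $\mathcal Y=\mathcal A^4$ in the projective case and $\mathcal Y=\mathcal A^6$ in the sphere case. Let $\mathcal X$ be the Banach space of pairs $X=(u,\zeta)$ with $u,u',u''\in\mathcal Y$ and $\zeta$ real, normed by
$$\|X\|_\varepsilon=|\zeta|+\|u\|+\|u'\|+\varepsilon\|u''\| .$$
The constants implicit in $\lesssim$ depend only on $\nu_*$, $\zeta_*$ and $r$. In particular they do not depend on the dimension.

The following estimate is the reason for working on a complex disc.

**Lemma 5.1.** *For all $\varepsilon>0$ and all $w$ with $w,w'\in\mathcal A$,*
$$\|w\|+\varepsilon\|w'\|\lesssim\big\|\tfrac\varepsilon2\varphi_*w'-y_*w\big\| .$$

*Proof.* On $\Gamma$ consider
$$G=-\frac{\varphi_*}{z\,y_*}=\frac{2(1-z^{-2})}{(1-z_*/z)(a+bz)} .$$
The numerator has positive real part because $r>1$, and the denominator has positive real part by (4.4). So $G(\Gamma)$ is a compact subset of $\mathbb C\setminus(-\infty,0]$. Hence $|1+tG|\gtrsim1$ on $\Gamma$, uniformly in $t\geq0$.

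Let $w\neq0$, and choose a point of $\Gamma$ where $|w|$ is maximal. There the angular derivative of $\log|w|$ vanishes and the radial derivative is nonnegative. So $j=zw'/w$ is real and nonnegative; this is Jack's lemma [Ja]. At this point
$$\big|\tfrac\varepsilon2\varphi_*w'-y_*w\big|=|y_*|\,\big|1+\tfrac{\varepsilon j}2G\big|\,\|w\|\gtrsim\|w\| .$$
The bound on $\varepsilon\|w'\|$ follows, because $\varphi_*$ has no zero on $\Gamma$. ∎

**Proposition 5.2.** *If $p,q$ are such that $\vartheta:=\varepsilon+|\nu-\nu_*|$ is sufficiently small, then $\mathcal F$ has a zero $X\in\mathcal X$ with $\|X-X_*\|_\varepsilon\lesssim\vartheta$.*

*Proof.* **Step 1: nonlinear estimates.** Suppose that $\vartheta$ and $\|X-X_*\|_\varepsilon$ are below a small fixed constant. Then the functions (3.6) are bounded away from zero on $\overline{\mathbb D}$. So $\mathcal F(X)$ can have poles only at $0$ and $1$, and Lemma 3.1 gives $\mathcal F(X)\in\mathcal Y$.

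Norms in $\mathcal Y$ can be computed on $\Gamma$. There the arguments in (3.5) stay in a fixed compact set on which $\mathcal G$ is smooth. Hence $\mathcal F$ is continuously differentiable. With $\mathcal L=d\mathcal F(X_*)$, and using $\mathcal F^0(X_*)=0$ at $\nu=\nu_*$, we get
$$\|\mathcal F(X_*)\|\lesssim\vartheta,\qquad\|(d\mathcal F(X)-\mathcal L)\tilde X\|\lesssim\|X-X_*\|_\varepsilon\|\tilde X\|_\varepsilon . \tag{5.1}$$

**Step 2: a uniform lower bound for $\mathcal L$.** Let $\tilde X=(\tilde u,\tilde\zeta)$. By (3.7), on $\Gamma$ we have
$$\big|\mathcal L\tilde X-\Theta\cdot(\tfrac\varepsilon2\varphi_*\tilde u''-y_*\tilde u')\big|\lesssim\|\tilde u\|+|\tilde\zeta|+\vartheta\|\tilde X\|_\varepsilon ,$$
where $\Theta$ is evaluated at $(\nu_*,\zeta_*)$. The matrix $\Theta$ is invertible on $\Gamma$. Apply Lemma 5.1 to each component of $\tilde u'$ and absorb the last term. For small $\vartheta$ this gives
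$$\|\tilde X\|_\varepsilon\lesssim\|\mathcal L\tilde X\|+\|\tilde u\|+|\tilde\zeta| . \tag{5.2}$$

We claim that, for small $\vartheta$,
$$\|\tilde X\|_\varepsilon\lesssim\|\mathcal L\tilde X\| . \tag{5.3}$$
Otherwise there are sequences with $\vartheta_j\to0$, $\|\tilde X_j\|_{\varepsilon_j}=1$ and $\|\mathcal L_j\tilde X_j\|\to0$. By the Arzelà–Ascoli theorem, a subsequence of $(\tilde u_j,\tilde\zeta_j)$ converges uniformly on $\overline{\mathbb D}$. The limit is nonzero by (5.2).

Inside $\mathbb D$ all derivatives converge locally uniformly, and in particular $\varepsilon_j\tilde u_j''\to0$. We can therefore pass to the limit in $\mathcal L_j\tilde X_j$ at each point of $\mathbb D\setminus\{0,1\}$. The limit pair lies in the kernel of the linearization of $\mathcal F^0$, contradicting Lemma 4.2. This proves (5.3).

**Step 3: $\mathcal L$ has index zero.** Fix $\varepsilon>0$, and write $\mathcal L\tilde X=\varepsilon\mathcal M\tilde u''+\mathcal K\tilde X$, where $\mathcal K$ contains no second derivatives. The matrix $\mathcal M$ is lower triangular, with diagonal
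$$\frac\varphi2\Big(\frac{x^2}A,\ \frac{(1-x)^2}B,\ -1,\ 1,\ \Big[\!\!\Big[\frac{C_0}C,\ \frac xU\Big]\!\!\Big]\Big).$$
Its off-diagonal entries come from $\bar E/C$ and $\bar E/\varphi$. They lie in $\mathcal A$ because $\varphi/C$ does. So $\mathcal K$ maps into $\mathcal Y$. It is bounded in terms of $|\tilde\zeta|+\|\tilde u\|+\|\tilde u'\|$, and hence is compact on $\mathcal X$.

The map $\tilde X\mapsto\tilde u''$ is onto $\mathcal Y$. Its kernel has dimension $2\cdot4+2=10$ in the projective case and $2\cdot6+3=15$ in the sphere case.

The diagonal entries of $\mathcal M$ have $3,3,2,2,[\![2,3]\!]$ zeros in $\overline{\mathbb D}$, counted with multiplicity, all at $0$ or $1$. So multiplication by $\mathcal M$ is Fredholm on $\mathcal Y$, of index $-10$ or $-15$ respectively. Thus $\mathcal L$ has index zero. By (5.3) it is invertible, with uniformly bounded inverse.

**Step 4: conclusion.** By (5.1), for a large fixed $K$ and small $\vartheta$, the map $X\mapsto X-\mathcal L^{-1}\mathcal F(X)$ is a contraction of the ball $\|X-X_*\|_\varepsilon\le K\vartheta$. Its fixed point is the required zero. ∎

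## 6. Proofs of the theorems

Fix an admissible $\nu_*$, and let $X$ be given by Proposition 5.2. Throughout, $\vartheta$ is sufficiently small.

The functions (2.3) $[\![$and $U,\lambda]\!]$ are holomorphic on $\mathbb D$ and within $O(\vartheta)$ of the model functions at $(\nu_*,\zeta_*)$. By Cauchy's estimates, the same closeness holds in every $C^j[0,1]$. In particular the positivity hypotheses of Lemma 2.1 hold. By Lemmas 2.1 and 2.2 we obtain a smooth shrinker on $\mathbb{CP}^N$, $\mathbb{HP}^N$ or $S^{4N+3}$, with $\Lambda=\varepsilon^{-1}+\eta>0$. The proof of Lemma 2.1 shows that it is real analytic.

### Proof of Theorem A

**The shrinkers are not Einstein.** The function $\varepsilon f'$ lies in $\mathcal A$. By (2.5), on $\Gamma$ we have
$$\varepsilon f'=\frac12\sum_{i=1}^2\frac{\nu_is_i}{1+s_iy}+\frac12\sum_{i=1}^2\frac{\nu_is_i^2y}{1+s_iy}+O(\vartheta)=\frac{m_1}2+O(\vartheta).$$
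By the maximum principle this also holds on $[0,1]$. Since $m_1\neq0$ at $(\nu_*,\zeta_*)$, the potential is strictly monotone in $x$. In particular it is not constant.

**There are at least $cN$ of them.** On a closed manifold a shrinker metric determines its potential up to a constant. The critical set of our $f$ has exactly two components, $\{x=0\}$ and $\{x=1\}$. Their dimensions determine $\{p,q\}$, which is therefore a homothety invariant.

For large $N$ the construction applies whenever $(p+1)/(N+1)$ lies in a fixed small interval around $\nu_*$. We may take this interval to exclude $\frac12$. This gives at least $cN$ different pairs $\{p,q\}$.

**The holonomy is generic.** Each of the three manifolds is simply connected, and its rational cohomology ring has a single generator. So it is not a product, and by de Rham's theorem the holonomy is irreducible. The metric is not Einstein. By Berger's classification [Be, Chapter 10], it is either Kähler or has full special orthogonal holonomy.

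On $\mathbb{HP}^N$ and $S^{4N+3}$ it cannot be Kähler, since $b_2=0$. On $\mathbb{CP}^N$, a parallel Kähler form would be harmonic, and hence invariant under $U(p+1)\times U(q+1)$. It would then have the form
$$\pm\sqrt{C/\varphi}\;dx\wedge\sigma\pm\tfrac12A\,d\theta_1\pm\tfrac12B\,d\theta_2 .$$
Closedness forces $|A'|=|B'|$. But $A'=2\nu_*+O(\vartheta)$ and $B'=-2(1-\nu_*)+O(\vartheta)$, with $\nu_*\neq\frac12$. So the metric is not Kähler.

By real analyticity, the local holonomy at every point is also the full special orthogonal group. Hence the metric is nowhere locally Kähler or locally reducible.

**The projective examples have positive curvature.** The dimension is unbounded, so we first reduce to a fixed manifold. Any tangent two-plane of $\mathbb{KP}^N$ is tangent to a submanifold $\mathbb P(W_1\oplus W_2)$, where $W_1\subset\mathbb K^{p+1}$ and $W_2\subset\mathbb K^{q+1}$ are three-dimensional over $\mathbb K$. Indeed, $W_i$ need only contain the $i$-th components of a lift of the base point and of two lifted vectors.

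This submanifold is a component of the fixed set of the isometry that is $+1$ on $W_1\oplus W_2$ and $-1$ on its orthogonal complement. It is therefore totally geodesic. Its induced metric is the metric (2.1) on $\mathbb{KP}^5$, with $p=q=2$ and the same functions $A,B,C,\varphi$. We conclude:

$(\ast)$ *Every sectional curvature of $g$ is a sectional curvature of the metric on $\mathbb{KP}^5$ with the same coefficients.*

As $\vartheta\to0$, these metrics on $\mathbb{KP}^5$ converge smoothly to the model metric $g_0$ at $(\nu_*,\zeta_*)$, by Lemma 2.1. By (3.1), $g_0$ is the base of a Riemannian submersion from an ellipsoid. The ellipsoid has positive sectional curvature, and by O'Neill's formula so does $g_0$. Hence $\sec_g>0$ for small $\vartheta$. ∎

### Proof of Theorem B

For $\mathbb K=\mathbb C$ the model has $x_0=\frac12$, so the ellipsoid metric (3.1) is
$$2\nu_*|dz_1|^2+2(1-\nu_*)|dz_2|^2 .$$
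As $\nu_*\to\frac12$, the model functions (2.3) converge smoothly to those of $g_{FS}$. Fix $\nu_*\ne\frac12$ so close to $\frac12$ that, on $\mathbb{CP}^5$, the model satisfies both inequalities of Theorem B with $\delta/2$ in place of $\delta$.

For each $N$ choose $p$ with $|\nu-\nu_*|\le1/(N+1)$. Then $\vartheta=O(1/N)$, and for large $N$ we obtain a non-Einstein shrinker $g$. The metric $\ell g$ has soliton constant $1/\varepsilon=2(N+1)$, and $\ell\to1$.

The eigenvalues of $g$ with respect to $g_{FS}$ are the ratios of corresponding coefficients in (2.1). These converge uniformly to the ratios for the model, so $\ell g$ satisfies the first inequality for large $N$. The second inequality follows from $(\ast)$. ∎

### Remark: comparison with the Li–Zhang obstruction

This remark is heuristic and is not used above. On $\mathbb{CP}^{2m-1}$, consider the deformation $(1+th)g_{FS}$ given by the first eigenfunction $h=2(x-\nu)$. For large $m$ and $\nu$ near $\frac12$, its second-order obstruction, divided by the volume, is about $4(\nu_2-\nu_1)/m$. At $\nu=\frac12$ this vanishes, and the third-order obstruction computed in [LZ] is about $12/m$. The truncated equation
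$$\frac{4(\nu_2-\nu_1)}m\cdot\frac{t^2}2+\frac{12}m\cdot\frac{t^3}6=0$$
has the nonzero root $t=\nu_1-\nu_2$. To first order in $t$, this rescales the metrics on the two singular orbits by $2\nu_1$ and $2\nu_2$. These are exactly the values $A_0(1)$ and $B_0(0)$ of our model. So the new shrinkers near $g_{FS}$ lie where the two obstructions that prove its rigidity cancel.
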